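\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[left=2cm,right=2cm,bottom=3cm,top=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Epi}{Epi}
\newcommand{\F}{\mathbb F}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{The Ramsey property for groups of measurable maps and Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A submeasure $\phi$ and a topological group $G$ determine the group $L_0(\phi,G)$ of measurable $G$-valued maps, with the topology of convergence in $\phi$. We prove that if $\phi$ is pathological, then $L_0(\phi,G)$ is extremely amenable for every $G$, amenable or not. This settles the amenability problem for these groups: $L_0(\phi,G)$ is amenable exactly when $G$ is amenable or $\phi$ is pathological. It also shows that every group with a bi-invariant metric bounded by $1$ embeds isometrically into an extremely amenable group with a bi-invariant metric.

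The starting point is a Ramsey lemma for equations over free groups. We deduce it from the Dual Ramsey Theorem, by a method that was devised for Banach spaces and operator spaces. The same lemma shows that the automorphism group of Tursi's universal homogeneous Banach lattice is extremely amenable.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{flow} of a topological group is a continuous action of the group on a nonempty compact Hausdorff space. The group is \emph{amenable} if each of its flows has an invariant probability measure, and \emph{extremely amenable} if each of its flows has a fixed point. Among locally compact groups, amenability is inherited by closed subgroups. Among arbitrary topological groups it says nothing about subgroups, since Pestov \cite{Pe02} proved that every topological group embeds into an extremely amenable one, namely the isometry group of a generalized Urysohn space.

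Much less is known about \emph{SIN groups}, that is, groups with a basis of conjugation-invariant neighborhoods of the identity. The metrizable ones are those that admit a compatible bi-invariant metric. The isometry groups used by Pestov are not SIN. Carderi and Thom \cite{CT} found that an amenable SIN group can contain a discrete nonabelian free group, and Alekseev, Schmidt, and Thom \cite{AST} observed this for the unitary group of the CAR algebra with the norm topology. One is led to ask whether every SIN group is a subgroup of an amenable SIN group. To our knowledge, this has been open even for countable discrete groups.

There is a classical construction that enlarges a group $G$ and preserves the SIN property. Given a submeasure $\phi$, one forms the group $L_0(\phi,G)$ of measurable maps with values in $G$. The first nontrivial extremely amenable group, due to Herer and Christensen \cite{HC}, was $L_0(\phi,\mathbb R)$ for a \emph{pathological} submeasure $\phi$, one that dominates no nonzero measure. For Lebesgue measure, extreme amenability was proved by Glasner \cite{Gl}, and independently by Furstenberg and Weiss, when $G$ is the circle, and by Pestov \cite{Pe02} when $G$ is amenable and locally compact. For diffuse submeasures it was proved by Farah and Solecki \cite{FS} when $G$ is compact solvable, and by Sabok \cite{Sa} when $G$ is abelian. Schneider and Solecki \cite{SS21} obtained it for all amenable $G$ and a class of submeasures that contains the pathological ones.

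All these theorems assume that $G$ is amenable. For Lebesgue measure the assumption is necessary, by a theorem of Pestov and Schneider \cite{PS}. The reason is that a mean on $L_0(\phi,G)$ can be transferred to $G$ by integration, and for this it is enough to have a nonzero measure below $\phi$; see \cite{SS21}. The amenability problem for $L_0(\phi,G)$ thus comes down to the case in which $\phi$ is pathological and $G$ is not amenable. The closest result that we know of in this case is the theorem of Schneider and Solecki \cite{SS24} that $L_0(\phi,G)$ has no nontrivial continuous unitary representations. This rules out invariant measures on nontrivial minimal flows, but it does not decide whether such flows exist.

In this paper we show that they do not. If $\phi$ is pathological, then $L_0(\phi,G)$ is extremely amenable for \emph{every} topological group $G$ (Theorem \ref{thm:main}). Hence $L_0(\phi,G)$ is amenable if and only if $G$ is amenable or $\phi$ is pathological (Theorem \ref{thm:classification}). The question about SIN groups has a positive answer as well. Every Hausdorff SIN group embeds into an extremely amenable SIN group that satisfies the same laws, and the embedding is isometric for bi-invariant metrics bounded by $1$ (Theorem \ref{thm:embedding}). It follows that there is a universal Polish SIN group that is extremely amenable, and that the generic bi-invariant pseudometric on the free group of countable rank is extremely amenable.

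Our approach comes from the work of Barto\v{s}ov\'a, L\'opez-Abad, Lupini, and Mbombo \cite{BLLM1,BLLM2} on the Gurarij space and its noncommutative analogue. In the spirit of the Kechris--Pestov--Todorcevic correspondence \cite{KPT}, they reduce extreme amenability to an approximate Ramsey property. They then code embeddings as words over a finite net of contractions, and apply the Dual Ramsey Theorem of Graham and Rothschild \cite{GR}. The decisive step is to order the net by norm. Composition with an embedding becomes a rigid surjection once the offending letters are replaced by slightly shorter ones.

We observe that this step does not need the compactness that provides the net. One can use as letters the elements of a \emph{free group}, equipped with heights that decrease with their length. The outcome is a finite system of equations that has the Ramsey property and whose small subsystems are all solvable (Lemma \ref{lem:taper}). A suitable submeasure allows one to solve different subsystems at different points, at a negligible cost. This handles the classical examples of pathological submeasures, and it gives all the results about SIN groups. For an arbitrary pathological submeasure we keep the same reduction, but we replace the Dual Ramsey Theorem by the deletion method of Erd\H os \cite{Er} and Erd\H os and Hajnal \cite{EH}.

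The lemma also applies in the linear setting from which it came. Tursi \cite{Tu} constructed the analogue $\mathfrak{BL}$ of the Gurarij space for Banach lattices. Extreme amenability is known for the group of the corresponding M-space \cite{FLMT}, but we are not aware of a previous result for $\mathfrak{BL}$. We prove that $\Aut(\mathfrak{BL})$ is extremely amenable.

Section \ref{sec:prelim} collects the notions that we need about submeasures and Ramsey properties. In Section \ref{sec:free} we prove the lemma on free groups and derive the embedding theorem. Section \ref{sec:all} treats arbitrary pathological submeasures, and Section \ref{sec:lattices} is devoted to Banach lattices.

\section{Groups of measurable maps and the Ramsey property}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. Topological groups are not assumed to be Hausdorff unless we say so.

\subsection{Submeasures}

Let $\mc A$ be a Boolean algebra of subsets of a nonempty set $\Omega$. A \emph{submeasure} is a monotone and subadditive function $\phi:\mc A\to[0,\infty)$ with $\phi(\emptyset)=0$. A \emph{measure} is a finitely additive submeasure.

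\begin{definition}[Pathological submeasures]
Let $\phi$ be a submeasure.
\begin{enumerate}[(a)]
\item $\phi$ is \emph{pathological} if the only measure $\mu\le\phi$ is $\mu=0$.
\item $\phi$ is \emph{uniformly pathological} if for every $\vep>0$ there is $m\geq1$ with the following property. For every $N$ there are $S_1,\dots,S_N\in\mc A$ with $\phi(S_j)<\vep$ such that each point of $\Omega$ lies outside fewer than $m$ of them.
\end{enumerate}
\end{definition}

If $\mu\le\phi$ is a measure, then the sets in (b) give $(N-m)\mu(\Omega)\le N\vep$. So (b) implies (a). The next example is a variant of the standard constructions \cite{HC,Ta80}.

\begin{example}\label{ex:sub}
For $l\ge1$ fix integers $1\le m_l\le N_l$ and a real number $c_l\ge 1/m_l$. Let $\mc A$ be the countable algebra of clopen subsets of
\[
\Omega=\prod_{l\ge1}\{T\subseteq[N_l]:|T|<m_l\}.
\]
For $j\in[N_l]$, say that the set $S_{l,j}=\{\omega:j\notin\omega_l\}$ has \emph{level} $l$ and \emph{cost} $c_l$. Let $\phi(A)$ be the infimum of the total costs of the finite families of such sets that cover $A$, truncated at $1$. This is a submeasure. A finite family covers $\Omega$ if and only if, for some $l$, it has at least $m_l$ members of level $l$. Therefore $\phi(\Omega)=1$.
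\begin{enumerate}[(a)]
\item Let $(m_l,N_l)$ run over all pairs with $1\le m\le N$, and let $c_l=1/m_l$. Then $\phi$ is uniformly pathological.
\item Let $c_l=1/l$, $m_l=l^2$, and $N_l=l^3$. A measure $\mu\le\phi$ satisfies $(l^3-l^2)\mu(\Omega)\le l^2$ for all $l$, so $\phi$ is pathological. It is not uniformly pathological. Indeed, fix $m$ and consider $N$ sets of submeasure less than $1$. Each is covered by a family with fewer than $l$ members of level $l$, for every $l$. If $N$ is large, then $m$ of these families agree on all levels below $m$. Their union has fewer than $l^2$ members of each level $l$, so some point lies outside $m$ of the given sets.
\end{enumerate}
\end{example}

\subsection{Groups of measurable maps}

Let $G$ be a topological group. We denote by $S(\phi,G)$ the group of all maps $x:\Omega\to G$ with finite range and with fibers in $\mc A$, under pointwise multiplication. The sets
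\[
N(U,\vep)=\{x\in S(\phi,G):\phi(\{\omega:x(\omega)\notin U\})<\vep\},
\]
where $\vep>0$ and $U$ is a neighborhood of the identity in $G$, form a basis at the identity for a group topology. We let $L_0(\phi,G)$ be the two-sided completion of the Hausdorff quotient of $S(\phi,G)$. Some authors use this name for $S(\phi,G)$ itself. The difference is immaterial here. Amenability and extreme amenability are not affected by passing to the Hausdorff quotient, to a dense subgroup, or to the completion; see \cite{GH,Pe06}.

\subsection{The approximate Ramsey property}

\begin{definition}[Approximate Ramsey property]
A topological group $H$ has the \emph{approximate Ramsey property (ARP)} if the following holds. For every finite $F\subseteq H$, every neighborhood $W$ of the identity, and every $r\geq1$, there is a finite $K\subseteq H$ such that every $r$-coloring of $K$ has a color class $K_0$ with $Fh\subseteq WK_0$ for some $h\in H$.
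\end{definition}

The following is one half of a well-known criterion \cite[Theorem 2.1.11]{Pe06}. We include the short proof.

\begin{proposition}\label{prop:ARP}
A topological group with the (ARP) is extremely amenable.
\end{proposition}

\begin{proof}
Let $H$ act continuously on a compact space $Y$, and fix $y\in Y$. Given a finite set $F\ni1$, a continuous map $c:Y\to[0,1]^d$, and $\vep>0$, consider the closed set
\[
Z=\{z\in Y:\|c(fz)-c(z)\|_\infty\le3\vep\text{ for all }f\in F\}.
\]
By compactness there is a neighborhood $W$ of the identity with $\|c(wz)-c(z)\|_\infty\le\vep$ for all $w\in W$ and $z\in Y$. Cut $[0,1]^d$ into $r$ pieces of diameter at most $\vep$, and take $K$ for $F$, $W$, and $r$. Color $x\in K$ by the piece that contains $c(xy)$. If $Fh\subseteq WK_0$, then all the points $c(fhy)$ lie within $\vep$ of one piece, and so $hy\in Z$.

Thus the sets $Z$ are nonempty. The intersection of finitely many of them contains another one, so they have a common point. This point is fixed by $H$.
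\end{proof}

\subsection{The Dual Ramsey Theorem}

Let $\mc P$ and $\mc Q$ be finite linear orders. A surjection $\tau:\mc Q\to\mc P$ is \emph{rigid} if the function $p\mapsto\min\tau^{-1}(p)$ is increasing. We write $\Epi(\mc Q,\mc P)$ for the set of rigid surjections. A composition of rigid surjections is rigid.

\begin{theorem}[Graham--Rothschild \cite{GR}]\label{thm:DRT}
Given $\mc P$, $\mc Q$, and $r$, there is $n$ such that, whenever $\Epi([n],\mc P)$ is colored with $r$ colors, some $e\in\Epi([n],\mc Q)$ gives the same color to all the maps $\tau\circ e$ with $\tau\in\Epi(\mc Q,\mc P)$.
\end{theorem}

\section{The Ramsey property for equations over free groups}\label{sec:free}

\subsection{Ramsey systems}

Let $\F_k$ be the free group on $a_1,\dots,a_k$, and let $|g|$ be the length of $g\in\F_k$.

\begin{definition}[Systems]
A \emph{$k$-system} consists of disjoint finite sets $V$ and $E$ and a map $v:E\times[k]\to V$. The elements of $E\times[k]$ are called \emph{links}. The link $(e,i)$ joins $e$ to $v(e,i)$, so the links are the edges of a bipartite multigraph on $V\cup E$.
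\begin{enumerate}[(a)]
\item The system is \emph{$r$-Ramsey} if for every $r$-coloring of $V$ there is $e\in E$ such that $v(e,1),\dots,v(e,k)$ have the same color.
\item A set $\Lambda$ of links is \emph{solvable} if there is $g:V\cup E\to\F_k$ with $g(v(e,i))=a_i\,g(e)$ for all $(e,i)\in\Lambda$.
\end{enumerate}
\end{definition}

The connection with the (ARP) is that we need to solve all the equations of a Ramsey system approximately.

\begin{lemma}\label{lem:reduction}
Let $H$ be a topological group. Suppose that for all $f_1,\dots,f_k\in H$, all $r$, and every neighborhood $W$ of the identity, there are an $r$-Ramsey $k$-system and elements $x_z\in H$, for $z\in V\cup E$, such that
\[
f_i\,x_e\,x_{v(e,i)}^{-1}\in W\qquad\text{for every link }(e,i).
\]
Then $H$ has the (ARP).
\end{lemma}

\begin{proof}
Let $K=\{x_z:z\in V\}$. A coloring of $K$ induces a coloring of $V$. If $e$ is monochromatic for the latter, take $h=x_e$.
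\end{proof}

The next lemma produces Ramsey systems that are covered by exact local solutions. Its proof adapts the one in \cite[Section 3.2]{BLLM2}, with heights in the role of norms.

\begin{lemma}\label{lem:taper}
For all $k,r,m\ge1$ there are an $r$-Ramsey $k$-system, an integer $n$, and maps
\[
\theta_t:V\cup E\to\{0,\dots,m\},\qquad g_t:V\cup E\to\F_k\qquad(t\in[n])
\]
with the following properties.
\begin{enumerate}[(1)]
\item For every $z\in V\cup E$ there is $t$ with $\theta_t(z)=m$.
\item $|\theta_t(e)-\theta_t(v(e,i))|\le1$ for every $t$ and every link $(e,i)$.
\item If $\theta_t(v(e,i))>0$, then $g_t(v(e,i))=a_i\,g_t(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the finite alphabets
\begin{align*}
\mc P&=\{0\}\cup\{(s,g):1\le s\le m,\ g\in\F_k,\ |g|\le2(m-s)\},\\
\mc Q&=\{0\}\cup\{(s,g,i):(s,g)\in\mc P\setminus\{0\},\ i\in[k]\}.
\end{align*}
Each letter has a \emph{height} and a \emph{value}. The letter $(s,g)$ has height $s$ and value $g$. The letter $(s,g,i)$ has height $s$ and value $a_i^{-1}g$. The letter $0$ has height $0$ and value $1$. Order $\mc P$ linearly, so that letters of smaller height come first. Order $\mc Q$ by putting $0$ first, and comparing the triples $(s,g,i)$ first by $(s,g)$ and then by $i$.

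For $j\in[k]$ define $\tau_j:\mc Q\to\mc P$ by $\tau_j(0)=0$ and
\[
\tau_j(s,g,i)=
\begin{cases}
(s,g)&\text{if }i=j,\\
(s-1,\,a_ja_i^{-1}g)&\text{if }i\ne j\text{ and }s\ge2,\\
0&\text{if }i\ne j\text{ and }s=1.
\end{cases}
\]
The second line is a letter of $\mc P$, because $|a_ja_i^{-1}g|\le2(m-s)+2$. The preimage of $(s,g)$ consists of $(s,g,j)$ and of letters of height $s+1$, so its least element is $(s,g,j)$. The least preimage of $0$ is $0$. Hence $\tau_j$ is a rigid surjection. Note also that $\tau_j$ lowers heights by $0$ or $1$, and that if $\tau_j(q)\ne0$, then the value of $\tau_j(q)$ is $a_j$ times the value of $q$.

Take $n$ from Theorem \ref{thm:DRT} for $\mc P$, $\mc Q$, and $r$. Put
\[
V=\Epi([n],\mc P),\qquad E=\Epi([n],\mc Q),\qquad v(e,j)=\tau_j\circ e,
\]
where $V$ and $E$ are regarded as disjoint. This system is $r$-Ramsey by the choice of $n$. For $z\in V\cup E$, let $\theta_t(z)$ and $g_t(z)$ be the height and the value of the letter $z(t)$. Then (1) holds because $z$ is onto, while (2) and (3) restate the two properties of $\tau_j$ noted above.
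\end{proof}

\begin{corollary}\label{cor:local}
For all $k,r,m\ge1$ there is an $r$-Ramsey $k$-system in which every set of fewer than $m$ links is solvable.
\end{corollary}

\begin{proof}
Take the system of Lemma \ref{lem:taper}. Distinct connected components of a set of links involve disjoint sets of nodes, so it suffices to solve a connected set $\Lambda$ with $|\Lambda|<m$. Choose a node $z$ of $\Lambda$ and $t$ with $\theta_t(z)=m$. By (2), $\theta_t$ is positive on all nodes of $\Lambda$. By (3), $g_t$ solves $\Lambda$.
\end{proof}

\subsection{The approximate Ramsey property and extreme amenability}

In a group of maps one can solve different sets of links at different points.

\begin{proposition}\label{prop:criterion}
Let $\phi$ be a submeasure. Suppose that for all $k,r\geq1$ and $\vep>0$ there are an $r$-Ramsey $k$-system and sets $S_\lambda\in\mc A$, indexed by its links, such that
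\begin{enumerate}[(i)]
\item $\phi(S_\lambda)<\vep$ for every link $\lambda$, and
\item $\{\lambda:\omega\notin S_\lambda\}$ is solvable for every $\omega\in\Omega$.
\end{enumerate}
Then $S(\phi,G)$ has the (ARP) for every topological group $G$.
\end{proposition}

\begin{proof}
Fix $f_1,\dots,f_k\in S(\phi,G)$, an integer $r$, and a neighborhood $N(U,\vep)$. Take the system and the sets given by the hypothesis. Let $\mc B$ be the finite algebra generated by the sets $S_\lambda$ and the fibers of the maps $f_i$.

Let $P$ be an atom of $\mc B$. By (ii), there is a solution $g_P:V\cup E\to\F_k$ of the set of links $\lambda$ with $P\cap S_\lambda=\emptyset$. Let $\rho_P:\F_k\to G$ be the homomorphism that sends $a_i$ to the value of $f_i$ on $P$. For $z\in V\cup E$, define $x_z\in S(\phi,G)$ to be equal to $\rho_P(g_P(z))$ on each atom $P$.

For every link $(e,i)$, the maps $f_ix_e$ and $x_{v(e,i)}$ agree outside $S_{(e,i)}$. By (i), it follows that $f_ix_ex_{v(e,i)}^{-1}\in N(U,\vep)$. Now apply Lemma \ref{lem:reduction}.
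\end{proof}

\begin{theorem}\label{thm:uniform}
If $\phi$ is uniformly pathological, then $S(\phi,G)$ has the (ARP) and $L_0(\phi,G)$ is extremely amenable, for every topological group $G$.
\end{theorem}

\begin{proof}
Given $k$, $r$, and $\vep$, let $m$ be the integer that the definition provides for $\vep$. Take the system of Corollary \ref{cor:local}, and apply the definition with $N$ equal to its number of links. We obtain sets $S_\lambda$ with $\phi(S_\lambda)<\vep$ such that $\{\lambda:\omega\notin S_\lambda\}$ always has fewer than $m$ elements, and hence is solvable. Propositions \ref{prop:criterion} and \ref{prop:ARP} complete the proof.
\end{proof}

\subsection{Groups with bi-invariant metrics}

In this subsection $\phi$ is the submeasure of Example \ref{ex:sub}(a). Thus $\phi$ is uniformly pathological, $\phi(\Omega)=1$, and $\mc A$ is countable. If the topology of $G$ is given by a bi-invariant pseudometric $d\le1$, then the topology of $S(\phi,G)$ is given by the bi-invariant pseudometric
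\[
d_\phi(x,y)=\inf\{\vep>0:\phi(\{\omega:d(x(\omega),y(\omega))>\vep\})\le\vep\}.
\]
Since $\phi(\Omega)=1$, we have $d_\phi\le1$, and $d_\phi$ agrees with $d$ on the constant maps.

\begin{theorem}\label{thm:embedding}
Every Hausdorff topological group $G$ is a topological subgroup of an extremely amenable Hausdorff group $\widetilde G$ with the following properties.
\begin{enumerate}[(1)]
\item $\widetilde G$ satisfies every group law that holds in $G$.
\item If $G$ is SIN, then so is $\widetilde G$.
\item Every compatible bi-invariant metric $d\le1$ on $G$ extends to a complete compatible bi-invariant metric on $\widetilde G$ that is bounded by $1$.
\item If $G$ is separable, then so is $\widetilde G$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\widetilde G=L_0(\phi,G)$, which is extremely amenable by Theorem \ref{thm:uniform}. For $\vep\le1$, the constant map with value $g$ belongs to $N(U,\vep)$ if and only if $g\in U$. So the constants give a topological embedding of $G$.

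A law of $G$ holds pointwise in $S(\phi,G)$, and it passes to $\widetilde G$ by continuity. If $U$ is invariant under conjugation, then so are $N(U,\vep)$ and the closure of its image in $\widetilde G$. This proves (1) and (2). For (3), use the metric induced by $d_\phi$. For (4), note that the maps with values in a given countable dense subset of $G$ form a countable dense subset of $S(\phi,G)$.
\end{proof}

Doucha \cite{Do} constructed a separable group with a bi-invariant metric bounded by $1$ that contains an isometric copy of every such group. This gives the second item below. The third is a noncommutative counterpart of a theorem of Melleray and Tsankov \cite{MT} on invariant metrics on abelian groups.

\begin{corollary}\label{cor:SIN}\mbox{}
\begin{enumerate}[(1)]
\item Every Polish SIN group, and in particular every countable discrete group, is a closed subgroup of an extremely amenable Polish SIN group that satisfies the same laws.
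\item There is an extremely amenable Polish group with a bi-invariant metric that contains an isometric copy of every separable group with a bi-invariant metric bounded by $1$.
\item Let $\mc D$ be the compact space of bi-invariant pseudometrics $d\le1$ on the free group $\F_\infty$ of countable rank, with the topology of pointwise convergence. Then $(\F_\infty,d)$ is extremely amenable for a comeager set of $d\in\mc D$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1): A Polish SIN group has a compatible bi-invariant metric bounded by $1$, and a Polish subgroup of a Polish group is closed. Apply Theorem \ref{thm:embedding}.

(2): Apply Theorem \ref{thm:embedding} to Doucha's group.

(3): Fix a finite $F\subseteq\F_\infty$, an integer $r$, and a rational $\vep>0$. The corresponding instance of the (ARP) asks for a finite set $K$, and for each of the finitely many colorings of $K$ an element $h$, subject to finitely many inequalities $d(fh,x)<\vep$. This is an open condition on $d$. So the set of $d$ with the (ARP) is a $G_\delta$.

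To see that it is dense, fix $d\in\mc D$ and $l\geq1$. The group $S(\phi,(\F_\infty,d))$ is countable. Hence there is a homomorphism from $\F_\infty$ onto it that sends each of the first $l$ generators to the corresponding constant map. The pullback of $d_\phi$ has the (ARP) by Theorem \ref{thm:uniform}, and it agrees with $d$ on $\F_l$.
\end{proof}

\section{The Ramsey property for all pathological submeasures}\label{sec:all}

For a general pathological submeasure we can only ensure that each point lies outside a small \emph{proportion} of the small sets. Example \ref{ex:sub}(b) shows that this is strictly weaker than what we used above. We therefore need systems in which the solvable sets of links are much larger.

\subsection{Covers by small sets}

The following characterization goes back to Christensen \cite{Ch}. We give a proof for the convenience of the reader.

\begin{lemma}\label{lem:Christensen}
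Let $\phi$ be pathological, and let $\vep,\delta>0$. There are $M\geq1$ and $S_1,\dots,S_M\in\mc A$, not necessarily distinct, such that $\phi(S_j)<\vep$ for all $j$ and each point of $\Omega$ lies outside at most $\delta M$ of them.
\end{lemma}

\begin{proof}
Suppose not. Call $S$ \emph{small} if $\phi(S)<\vep$, and let $\mc B\subseteq\mc A$ be a finite subalgebra. No probability distribution on the small sets of $\mc B$ misses every atom of $\mc B$ with probability less than $\delta$, for otherwise a rational approximation of it would give the required sequence. By the minimax theorem, there is a probability measure $\mu$ on $\mc B$ with $\mu(\Omega\setminus S)\ge\delta$ for all small $S\in\mc B$.

Choose $B\in\mc B$ that minimizes $\mu(\Omega\setminus B)+2\phi(B)/\vep$. Comparison with $\emptyset$ gives $\phi(B)\le\vep/2$, and hence $\mu(\Omega\setminus B)\ge\delta$. For $A\in\mc B$, comparison with $A\cup B$ gives
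\[
\mu(A\setminus B)\le\frac2\vep\bigl(\phi(A\cup B)-\phi(B)\bigr)\le\frac2\vep\,\phi(A).
\]
So $\nu_{\mc B}(A)=\frac\vep2\mu(A\setminus B)$ is a measure on $\mc B$ that lies below $\phi$ and has total mass at least $\vep\delta/2$. A pointwise cluster point of the net $(\nu_{\mc B})$ is a nonzero measure on $\mc A$ below $\phi$. This is a contradiction.
\end{proof}

\subsection{Sparse Ramsey systems}

The essential feature of the next lemma is that $\delta$ does not depend on $M$.

\begin{lemma}\label{lem:sparse}
For all $k,r\geq1$ there is $\delta>0$ with the following property. For every $M\geq1$ there are an $r$-Ramsey $k$-system and a labeling $j:E\times[k]\to[M]$ of its links such that $j^{-1}(T)$ is solvable for every $T\subseteq[M]$ with $|T|\le\delta M$.
\end{lemma}

\begin{proof}
Put $D=16r^k$ and $\delta=1/(2kD)$. Given $M$, let $n=2^M$, and take disjoint sets $V$ and $E$ with $|V|=n$ and $|E|=Dn$. Choose all the values $v(e,i)\in V$ and $j(e,i)\in[M]$ independently and uniformly at random.

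Let $V_0\subseteq V$ have at least $n/r$ elements. The number of $e\in E$ with $v(e,i)\in V_0$ for all $i$ is a binomial variable with mean at least $Dnr^{-k}=16n$. By Chernoff's inequality, it is less than $8n$ with probability at most $\exp(-2n)$. Since $2^n\exp(-2n)<1/2$, the following holds with probability greater than $1/2$:
\begin{equation}\label{eq:dense}
\text{for every $V_0\subseteq V$ with $|V_0|\ge n/r$, at least $8n$ elements $e\in E$ have all $v(e,i)$ in $V_0$.}
\end{equation}

Next, fix $T\subseteq[M]$ with $|T|\le\delta M$. A cycle of length $2\ell$ in the multigraph of links, where $\ell\ge1$, is described by $\ell$ distinct elements of $E$, by $\ell$ distinct elements of $V$, and by two distinct indices in $[k]$ for each of the chosen elements of $E$. There are at most $(Dn)^\ell n^\ell k^{2\ell}$ descriptions. Each of them prescribes the endpoints of $2\ell$ distinct links. The probability that these links have the prescribed endpoints and have labels in $T$ is at most $(\delta/n)^{2\ell}$. Hence the expected number of cycles in $j^{-1}(T)$ is at most
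\[
\sum_{\ell\ge1}(Dk^2\delta^2)^\ell=\sum_{\ell\ge1}(4D)^{-\ell}\le1.
\]
There are at most $2^M=n$ sets $T$. By Markov's inequality, with probability at least $1/2$ the sets $j^{-1}(T)$ contain at most $2n$ cycles altogether.

Fix an outcome for which this bound and \eqref{eq:dense} both hold. From each of these cycles delete one element of $E$, together with its links. Every $r$-coloring of $V$ has a class with at least $n/r$ elements. By \eqref{eq:dense}, at least $6n$ of the remaining $e\in E$ have all $v(e,i)$ in that class. So the remaining system is $r$-Ramsey.

In this system each of the sets $j^{-1}(T)$ is a forest. A forest is solvable: assign the value $1$ to one node of each tree, and let the equations determine the other values along the unique paths from that node.
\end{proof}

\subsection{Amenability of \texorpdfstring{$L_0(\phi,G)$}{L0}}

\begin{theorem}\label{thm:main}
If $\phi$ is pathological, then $S(\phi,G)$ has the (ARP) and $L_0(\phi,G)$ is extremely amenable, for every topological group $G$.
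\end{theorem}

\begin{proof}
Fix $k$, $r$, and $\vep$. Let $\delta$ be given by Lemma \ref{lem:sparse}, and let $S_1,\dots,S_M$ be given by Lemma \ref{lem:Christensen} for $\vep$ and $\delta$. Now take the system and the labeling $j$ that Lemma \ref{lem:sparse} provides for this $M$. Attach to each link $\lambda$ the set $S_{j(\lambda)}$.

For $\omega\in\Omega$, the set $T=\{l\in[M]:\omega\notin S_l\}$ has at most $\delta M$ elements. Therefore $\{\lambda:\omega\notin S_{j(\lambda)}\}=j^{-1}(T)$ is solvable. The conclusion follows from Propositions \ref{prop:criterion} and \ref{prop:ARP}.
\end{proof}

Combining this with the known arguments for the other cases \cite{PS,SS21}, we obtain the full picture.

\begin{theorem}\label{thm:classification}
Let $\phi$ be a submeasure and let $G$ be a topological group. Then $L_0(\phi,G)$ is amenable if and only if $G$ is amenable or $\phi$ is pathological. If $G$ is not amenable, the following are equivalent:
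\begin{enumerate}[(1)]
\item $\phi$ is pathological.
\item $L_0(\phi,G)$ is extremely amenable.
\item $L_0(\phi,G)$ is amenable.
\end{enumerate}
\end{theorem}

\begin{proof}
If $G$ is amenable, then $S(\phi,G)$ is a directed union of continuous homomorphic images of finite powers of $G$. So it is amenable, by the standard permanence properties \cite{GH}. In view of Theorem \ref{thm:main}, it remains to show that $G$ is amenable whenever $S(\phi,G)$ is amenable and $\phi$ is not pathological.

Let $\mu$ be a probability measure on $\mc A$ with $\mu\le C\phi$ for some constant $C$. Recall that a group is amenable if and only if its bounded right-uniformly continuous functions admit a left-invariant mean \cite{GH}. For such a function $c$ on $G$, define
\[
\widehat c(x)=\int c(x(\omega))\,d\mu(\omega)\qquad(x\in S(\phi,G)).
\]
Suppose that $|c(ug)-c(g)|\le\vep$ for all $u\in U$ and $g\in G$. Then
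\[
|\widehat c(wx)-\widehat c(x)|\le\vep+2C\vep\|c\|_\infty\qquad\text{for all }w\in N(U,\vep)\text{ and }x\in S(\phi,G).
\]
Thus $\widehat c$ is right-uniformly continuous. The map $c\mapsto\widehat c$ is linear, positive, and unital, and it commutes with left translation by elements of $G$. Composing it with an invariant mean on $S(\phi,G)$ gives an invariant mean on $G$.
\end{proof}

In particular, a submeasure $\phi$ is pathological if and only if $L_0(\phi,\F_2)$ is amenable, where $\F_2$ is discrete.

\section{The Ramsey property for Banach lattices}\label{sec:lattices}

In a normed structure the local solutions of Lemma \ref{lem:taper} can be multiplied by their heights and placed side by side. Let $X$ be a Banach space, an operator space, or a Banach lattice. By an \emph{embedding} we mean, respectively, a linear isometry, a linear complete isometry, or an isometric lattice homomorphism. The group $\Aut(X)$ of surjective embeddings of $X$ into itself carries the topology of pointwise convergence.

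\begin{theorem}\label{thm:linear}
Suppose that $X\oplus_\infty X$ embeds into $X$, and that every embedding of $X$ into itself is a pointwise limit of automorphisms. Then $\Aut(X)$ has the (ARP), and hence is extremely amenable.
\end{theorem}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:reduction}. Fix $f_1,\dots,f_k\in\Aut(X)$, an integer $r$, and a basic neighborhood
\[
W=\{u\in\Aut(X):\|u^{-1}\xi-\xi\|<\vep\text{ for all }\xi\in A\},
\]
where $A$ is a finite subset of the unit ball. Apply Lemma \ref{lem:taper} with $m>3/\vep$, and let $\rho:\F_k\to\Aut(X)$ be the homomorphism with $\rho(a_i)=f_i$. For $z\in V\cup E$ define
\[
y_z:X\to\ell_\infty^n(X),\qquad y_z(\xi)=\Bigl(\frac{\theta_t(z)}{m}\,\rho(g_t(z))^{-1}\xi\Bigr)_{t\in[n]}.
\]
Each coordinate of $y_z$ is an automorphism multiplied by a scalar in $[0,1]$. By property (1) of the lemma, one of these scalars equals $1$. So $y_z$ is an embedding.

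We claim that $\|y_ef_i^{-1}-y_{v(e,i)}\|\le1/m$ for every link $(e,i)$. Consider a coordinate $t$. If $\theta_t(v(e,i))>0$, then property (3) gives $\rho(g_t(v(e,i)))^{-1}=\rho(g_t(e))^{-1}f_i^{-1}$, and by property (2) the two scalars differ by at most $1/m$. If $\theta_t(v(e,i))=0$, then one scalar vanishes and the other is at most $1/m$. This proves the claim.

By induction on $n$, there is an embedding $J:\ell_\infty^n(X)\to X$. For each $z$ choose $x_z\in\Aut(X)$ such that $x_z^{-1}$ is within $1/m$ of $Jy_z$ at every point of $A\cup\bigcup_if_i^{-1}(A)$. If $u=f_ix_ex_{v(e,i)}^{-1}$ and $\xi\in A$, then
\[
\|u^{-1}\xi-\xi\|=\|x_e^{-1}f_i^{-1}\xi-x_{v(e,i)}^{-1}\xi\|\le\frac3m<\vep.
\]
Hence $u\in W$, as required.
\end{proof}

Tursi \cite{Tu} proved that there is a separable Banach lattice $\mathfrak{BL}$ with the following two properties. Every separable Banach lattice embeds into $\mathfrak{BL}$. Every embedding of a finitely generated closed sublattice of $\mathfrak{BL}$ into $\mathfrak{BL}$ can be approximated on the generators, as closely as desired, by an automorphism of $\mathfrak{BL}$. These properties give the two hypotheses of Theorem \ref{thm:linear}.

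\begin{corollary}
The group of lattice isometries of $\mathfrak{BL}$ onto itself is extremely amenable.
\end{corollary}

\begin{remark}
The Gurarij space and the noncommutative Gurarij space also satisfy the hypotheses of Theorem \ref{thm:linear}. Their groups were shown to be extremely amenable in \cite{BLLM1,BLLM2}. The argument above uses neither finite-dimensional injective building blocks nor exactness.
\end{remark}

\end{document}
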